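\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\newtheorem*{claim}{Claim}
\newenvironment{subproof}{\begin{proof}[Proof of claim]}{\end{proof}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\qfor}{\quad\text{for }}

\begin{document}
\title[The length of asymptotic paths]{On a problem of Erd\H{o}s concerning the length of asymptotic paths}
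\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1960, Hayman conjectured that an entire function of finite order tends to infinity along a path whose length in the disc of radius $r$ is $O(r)$. This turned out to be false. Erd\H{o}s asked how short such a path can be made, in terms of the maximum modulus $M(r,f)$.

We answer this question. Every transcendental entire function $f$ tends to infinity along a path whose length in the disc of radius $r$ is at most $(1+o(1))\,r\sqrt{\log\log M(r,f)}$. This is sharp, including the constant, for functions of every order. We also find the sharp bound for functions of given finite order in the Eremenko-Lyubich class, and show that no such estimate holds for finite asymptotic values.
\end{abstract}
\maketitle

\section{Introduction}
Let $f$ be a transcendental entire function, and write $M(r,f):=\max_{|z|=r}|f(z)|$. The \emph{order} $\rho(f)$ and the \emph{lower order} $\lambda(f)$ are the upper and lower limits of
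\[
\frac{\log\log M(r,f)}{\log r}
\]
as $r\to\infty$. By Iversen's theorem, there is a curve along which $f$ tends to infinity. Our concern is how long this curve has to be.

\begin{definition}
A \emph{path to infinity} is a locally rectifiable curve $\Gamma\colon[0,\infty)\to\C$ with $\Gamma(t)\to\infty$ as $t\to\infty$. We denote by $\ell(r,\Gamma)$ the total length of the part of $\Gamma$ that lies in $\{|z|<r\}$. If $f(z)\to\infty$ along $\Gamma$, then we call $\Gamma$ an \emph{asymptotic path} of $f$.
\end{definition}

Hayman \cite{Hay60} showed that if $\log M(r,f)=O((\log r)^2)$, then some ray is an asymptotic path. In a lecture of 1960 he conjectured that every function of finite order has an asymptotic path with $\ell(r,\Gamma)=O(r)$; see \cite{GE}. Erd\H{o}s later repeated this question, and posed the general problem of finding a path for which $\ell(r,\Gamma)$ grows as slowly as possible, and of estimating $\ell(r,\Gamma)$ in terms of $M(r,f)$. This is Problem~2.41 in \cite{HL}; see also Problem~2.7 there.

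Hayman's conjecture was disproved by Gol'dberg and Eremenko \cite{GE}, for every order, and independently by Toppila \cite{Top80}. In their examples $\ell(r,\Gamma)/r$ is unbounded for each asymptotic path. In the other direction, Chang \cite{Chang} proved that a function of finite order $\rho$ has an asymptotic path with
\begin{equation}\label{eq:chang}
\ell(r,\Gamma)=O(r^{1+\rho/2+\epsilon}),\qfor\epsilon>0.
\end{equation}
As far as we know, this is the best general bound to date; compare \cite[Update~2.7]{HL}. Related estimates can be found in \cite{LRW,Top84,Wu}.

Our aim is to solve the problem of Erd\H{o}s. The first result shows that the dependence on $M(r,f)$ is far weaker than \eqref{eq:chang} suggests. It needs no assumption on the growth of $f$. We write $\lambda_*(f):=\min\{\lambda(f),1/2\}$.

\begin{theorem}\label{theo:main}
Every transcendental entire function $f$ has an asymptotic path $\Gamma$ with the following properties.
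\begin{enumerate}[(a)]
\item As $r\to\infty$,
\[
\ell(r,\Gamma)\le(1+o(1))\,r\sqrt{\log\log M(r,f)}.
\]
\item As $z\to\infty$ along $\Gamma$,
\[
\frac{\log|f(z)|}{\log|z|}\to\infty\quad\text{and}\quad\liminf\frac{\log\log|f(z)|}{\log|z|}\ge\lambda_*(f).
\]
\item If $\rho(f)<\infty$, then
\[
\limsup_{r\to\infty}\frac{\ell(r,\Gamma)}{r\sqrt{\log r}}\le\sqrt{\rho(f)-\lambda_*(f)}.
\]
\end{enumerate}
\end{theorem}

Paths with the first property in (b) go back to Boas (see \cite[Problem~2.6]{HL} and \cite{LRW}), and paths with the second to Chang \cite{Chang}. What is new is (a) and (c). Next we show that (a) cannot be improved by any constant factor, whatever the order.

\begin{theorem}\label{theo:sharp}
Suppose that $0\le\rho\le\infty$. Then there is a transcendental entire function $f$ of order $\rho$, all of whose asymptotic paths $\Gamma$ satisfy
\[
\limsup_{r\to\infty}\frac{\ell(r,\Gamma)}{r\sqrt{\log\log M(r,f)}}\ge1
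\quad\text{and}\quad
\limsup_{r\to\infty}\frac{\ell(r,\Gamma)}{r\sqrt{\log r}}\ge\sqrt{\rho}.
\]
\end{theorem}

A transcendental entire function belongs to the \emph{Eremenko-Lyubich class} $\B$ if its critical and finite asymptotic values form a bounded set. Such a function has lower order at least $1/2$; see, for example, \cite[Section~1]{Rem}. So in this class the bound in (c) is $\sqrt{\rho(f)-1/2}$. This too is attained.

\begin{theorem}\label{theo:B}
Suppose that $1/2<\rho<\infty$. Then there is a function $f\in\B$ of order $\rho$, all of whose asymptotic paths $\Gamma$ satisfy
\[
\limsup_{r\to\infty}\frac{\ell(r,\Gamma)}{r\sqrt{\log r}}\ge\sqrt{\rho-1/2}.
\]
\end{theorem}

Problem~2.41 also mentions paths on which $f$ has a finite limit, and it was shown in \cite{GE} that $\ell(r,\Gamma)=O(r)$ can fail for these as well. We show that they may have to be longer by a power of $r$. Hence Theorem~\ref{theo:main} is special to the value infinity.

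\begin{theorem}\label{theo:finite}
There exist $c>0$ and a function $f\in\B$ of finite order, having $0$ as an asymptotic value, with the following property. If $f$ is bounded on a path to infinity $\Gamma$, then $\ell(r,\Gamma)\ge r^{1+c}$ for all sufficiently large $r$.
\end{theorem}

\begin{remark}
We have not determined the largest possible $c$ in Theorem~\ref{theo:finite} for a given order.
\end{remark}

Our starting point is the method used by Pardo-Sim\'on and Sixsmith \cite{PS} to prescribe discontinuities of the maximum modulus set. They build the required behaviour into the shape of a single winding tract, realise the tract by Rempe-Gillen's theorem on Cauchy integrals \cite{Rem}, and bound the order using the Ahlfors distortion theorem. We follow this plan, and compute exactly how much growth a given amount of winding costs. Theorem~\ref{theo:main} says that no function can force its asymptotic paths to wind more cheaply.

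Several other ideas are borrowed. Spiral barriers were used in \cite{GE,Top80}, and both infinite products and Cauchy integrals appear in \cite{GE}. Lemma~\ref{lem:area} is a version, for domains of arbitrary connectivity, of a length-area estimate of Beurling, and we prove it by Carleman's method; see \cite{GM} for both. Paths built from steps, each of which increases $\log|f|$, occur in \cite{LRW}.

\subsection*{Structure}
Section~\ref{S.spiral} looks at a single spiral, which explains the form of our results. Section~\ref{S.background} collects the tools for the examples. We prove Theorem~\ref{theo:main} in Section~\ref{S.main}, Theorems~\ref{theo:sharp} and~\ref{theo:B} in Section~\ref{S.order}, and Theorem~\ref{theo:finite} in Section~\ref{S.finite}.

\subsection*{Notation}
We write $\HH$ for the right half-plane, and $D(a,r)$ for the open Euclidean disc with centre $a$ and radius $r$. The Lebesgue measure of $E\subset\R$ is $|E|$. A Jordan curve \emph{surrounds} the points of its bounded complementary component.

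\section{A single spiral}\label{S.spiral}
For an integer $N\ge4$, consider the arc
\[
\Sigma_N:=\{se^{2\pi iNs}\colon 1/N\le s\le1\}.
\]
It turns the unit disc into a corridor of width about $1/N$ and length about $\pi N$.

\begin{lemma}\label{lem:spiral}
A curve that joins $\{|z|=1/N\}$ to $\{|z|=1\}$ without meeting $\Sigma_N$ has length at least $\pi N-O(\sqrt N)$ in $D(0,1)$.
\end{lemma}
\begin{proof}
Stop the curve when it first reaches the unit circle. Set $m:=\lfloor\sqrt N\rfloor$ and, for $1\le k\le m$, let $w_k$ be its last point of modulus $k/m$. Between $w_k$ and $w_{k+1}$ we have $k/m\le|z|\le1$, and a continuous branch of $\arg z-2\pi N|z|$ omits $2\pi\mathbb{Z}$. So $\arg z$ increases there by at least $2\pi(N/m-1)$. The length is therefore at least
\[
\sum_{k=1}^{m-1}\frac km\cdot2\pi\Big(\frac Nm-1\Big)=\pi(m-1)\Big(\frac Nm-1\Big)=\pi N-O(\sqrt N).\qedhere
\]
\end{proof}

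In a straight corridor of width $w$ and length $L$, the harmonic function $e^{\pi x/w}\sin(\pi y/w)$ grows by the factor $e^{\pi L/w}$. For the spiral this suggests a factor of about $e^{\pi^2N^2}$. So if $\log|f|$ behaves like this function, we expect that forcing a length of $\pi Nr$ in $D(0,r)$ adds $(\pi N)^2$ to $\log\log M(r,f)$. Lemma~\ref{lem:cost} below gives the rigorous estimate that we need.

\section{Background to the examples}\label{S.background}
The following is \cite[Theorem~1.7]{Rem}. Here $\log_+t:=\max\{0,\log t\}$.

\begin{theorem}\label{theo:rempe}
Let $H:=\{x+iy\colon x>-14\log_+|y|\}$. Suppose that $T'\subset\C$ is an unbounded simply-connected domain, and that $\Psi\colon T'\to H$ is a conformal isomorphism with $\Psi^{-1}(w)\to\infty$ as $w\to\infty$. Then there is $f\in\B$ such that, as $z\to\infty$, we have $f(z)=e^{\Psi(z)}+O(1/z)$ for $z\in T'$, and $f(z)=O(1/z)$ for $z\notin T'$.
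\end{theorem}

We apply this to slit planes. Suppose that $\sigma$ is a simple curve from $0$ to $\infty$, and set $T:=\C\setminus\sigma$. Let $Z\colon T\to\HH$ be a conformal isomorphism under which the two ends $0$ and $\infty$ of $\sigma$ correspond to $0$ and $\infty$ respectively. By Carath\'eodory's theorem, $Z^{-1}$ extends continuously to $\overline\HH\cup\{\infty\}$. Set $P:=\Rea Z$ on $T$ and $P:=0$ on $\sigma$, so that $P$ is continuous on $\C$, and write $P^*(r):=\max_{|z|=r}P(z)$.

\begin{proposition}\label{prop:slit}
There is $f\in\B$ such that, as $z\to\infty$, we have $f(z)\to0$ on $\sigma$, and
\[
f(z)=\frac{e^{Z(z)}}{(Z(z)+14)^{14}}+O(1),\qfor z\in T.
\]
In particular, $\log M(r,f)\le P^*(r)+O(1)$.
\end{proposition}
\begin{proof}
The map $\chi(\zeta):=\zeta-14\log(\zeta+14)$ has $\Rea\chi'>0$ on $\HH$, so it is univalent there, and it tends to infinity with $\zeta$. For real $y$,
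\[
|\Ima\chi(iy)|=|y-14\arctan(y/14)|\le|y|\quad\text{and}\quad\Rea\chi(iy)<-14\log_+|y|.
\]
So the boundary of $\chi(\HH)$ does not meet $H$. Since $H$ is connected and meets $\chi(\HH)$, it lies in $\chi(\HH)$. Now apply Theorem~\ref{theo:rempe} to $\Psi:=\chi\circ Z$ on $T':=\Psi^{-1}(H)$, and note that $\Rea\Psi\le0$ on $T\setminus T'$.
\end{proof}

We also need a special case of the Ahlfors distortion theorem \cite[Chapter~IV, \S4]{Nev}.

\begin{theorem}\label{theo:ahlfors}
Suppose that $\psi\colon\R\to\R$ is continuous, and that $\phi$ maps the domain $\{x+iy\colon\psi(x)<y<\psi(x)+2\pi\}$ conformally onto $\{|\Ima w|<\pi/2\}$, with $\Rea\phi\to\pm\infty$ as $x\to\pm\infty$. If $x'-x>4\pi$, then
\[
\inf_{\Rea w=x'}\Rea\phi(w)-\sup_{\Rea w=x}\Rea\phi(w)\ge\frac{x'-x}{2}-4\pi.
\]
\end{theorem}

The next lemma bounds the cost of winding. Set $\kappa:=e^{8\pi}$.

\begin{lemma}\label{lem:cost}
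Suppose that $\sigma=\{se^{i\vartheta(s)}\colon s\ge0\}$, where $\vartheta$ is real, continuous and piecewise linear. Then
\[
\log\frac{P^*(b)}{P^*(a)}\le\frac12\log\frac ba+\frac12\int_0^{\kappa b}s\,\vartheta'(s)^2\,ds+\log\kappa,\qfor0<a<b.
\]
\end{lemma}
\begin{proof}
Let $\alpha(r)$ and $\beta(r)$ be the infimum and supremum of $\log|Z|$ on the crosscut $T\cap\{|z|=r\}$. The image of this crosscut separates $0$ from $\infty$ in $\HH$, and so meets the real axis. Hence $\alpha(r)\le\log P^*(r)\le\beta(r)$. Theorem~\ref{theo:ahlfors}, applied to $\log Z(e^w)$, gives $\beta(r)\le\alpha(\kappa r)$. So it is enough to bound $L:=\alpha(\kappa b)-\beta(a/\kappa)$, and we can assume that $L>0$.

Let $\omega:=|Z'/Z|$ where $\beta(a/\kappa)<\log|Z|<\alpha(\kappa b)$, and let $\omega:=0$ elsewhere. The integral of $\omega^2$ over $T$ is the area of a rectangle, namely $\pi L$. For $0<t<2\pi$, the image under $\log Z$ of the curve $se^{i(\vartheta(s)+t)}$, $a/\kappa\le s\le\kappa b$, crosses this rectangle. By the Cauchy-Schwarz inequality,
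\[
L^2\le\int_{a/\kappa}^{\kappa b}\omega(se^{i(\vartheta(s)+t)})^2\,s\,ds\cdot\int_{a/\kappa}^{\kappa b}\big(1+s^2\vartheta'(s)^2\big)\frac{ds}s.
\]
Integrating over $t$, we find that $L$ is at most half of the last integral, as required.
\end{proof}

\section{Proof of Theorem~\ref{theo:main}}\label{S.main}
Fix a transcendental entire function $f$, and set $u:=\log|f|$. The proof has three stages. First we show that $u$ grows quickly along any long corridor of small area. Next we construct $\Gamma$ by repeatedly moving to the point within reach at which $u$ is largest. This rule makes different steps use up different parts of the plane, and in the last stage we add up the areas.

In this section lengths, areas and gradients refer to the \emph{cylindrical} metric $|dz|/|z|$ on $\C\setminus\{0\}$, unless we call them Euclidean.

Suppose that $z_0\ne0$ and $u(z_0)>c$. The \emph{inner distance} from $z_0$ to $z$ in $\{u>c\}$ is the infimum of the lengths of the curves that join them in $\{u>c\}\setminus\{0\}$. The \emph{ball} $B(z_0,t;c)$ is the domain where this distance is less than $t$. We say that a ball is \emph{encircling} if it contains a Jordan curve that surrounds the origin. Observe that a ball of radius $t$ has area at most $4\pi t$, and can be encircling only if $t>\pi$.

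\begin{lemma}\label{lem:area}
Suppose that $B=B(z_0,d;c)$ is not encircling, and that $u-c\le m\,(u(z_0)-c)$ on $B$. Then
\[
d\le\sqrt{\area B}\,\bigg(\sqrt{\frac{\log m}{\pi}}+3\bigg).
\]
\end{lemma}
\begin{proof}
Set $A:=\area B$ and $v:=(u-c)/(u(z_0)-c)$. Choose $b\in(0,1/2)$ so that $f'\ne0$ on $\{v=b\}$, and set $h:=\max\{v-b,0\}$. Then $h$ is subharmonic on $\C$, we have $h(z_0)\ge1/2$, and $h\le m$ on $B$.

Let $\Omega$ be the component of $\{v>0\}\setminus\{0\}$ that contains $z_0$, and let $\delta$ be the inner distance from $z_0$, which is locally $1$-Lipschitz on $\Omega$. The set
\[
K:=\{z\in\Omega\colon v(z)\ge b\text{ and }\delta(z)\le d\}
\]
is a compact subset of $\Omega$. Fix $\epsilon\in(0,d/2)$. Mollifying $\delta$ in the coordinate $\log z$, we obtain a smooth function $\tau$ on a neighbourhood of $K$, with $|\tau-\delta|<\epsilon$ and $|\nabla\tau|\le1$. Let $\theta(t)$ be the length of $K\cap\{\tau=t\}$. By the coarea formula $\int_\epsilon^{d-\epsilon}\theta\,dt\le A$, and so
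\begin{equation}\label{eq:CS}
\int_F\frac{dt}{\theta(t)}\ge\frac{|F|^2}{A},\quad\text{for measurable }F\subset(\epsilon,d-\epsilon).
\end{equation}

Call $t\in(\epsilon,d-\epsilon)$ \emph{regular} if $\nabla\tau\ne0$ on $K\cap\{\tau=t\}$, and this level set meets $\{v=b\}$ transversally. The regular values form an open set, which has full measure by Sard's theorem. For regular $t$, let $X_t\subset B$ be the component of $K\cap\{\tau\le t\}$ that contains $z_0$. It is a compact surface with corners, with $z_0$ in its interior, and is bounded by finitely many disjoint piecewise smooth Jordan curves. Let $J_t$ be the outer one, and let $Y_t$ be the domain that $J_t$ surrounds. By hypothesis, $0\notin\overline{Y_t}$. Set $I_t:=J_t\cap\{v>b\}$, so that $\tau=t$ on $I_t$ and $h=0$ on $J_t\setminus I_t$.

The vector field $h\nabla h$ is locally Lipschitz, with divergence $|\nabla h|^2$ almost everywhere. Hence
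\begin{equation}\label{eq:energy}
E(t):=\iint_{Y_t}|\nabla h|^2=\int_{I_t}h\,\frac{\partial h}{\partial n}\,ds.
\end{equation}
The domains $Y_t$ increase with $t$, so $E$ extends to a non-decreasing function on $(\epsilon,d-\epsilon)$. If a compact subset of $I_t$ flows along $\nabla\tau/|\nabla\tau|^2$ for a short time $\eta$, then it sweeps out a subset of $\overline{Y_{t+\eta}}\setminus Y_t$. Since $|\nabla\tau|\le1$, it follows that
\begin{equation}\label{eq:Eprime}
E'(t)\ge\int_{I_t}|\nabla h|^2\,ds,\quad\text{for almost every }t.
\end{equation}

Let $\mathcal C$ be the set of regular $t$ for which $I_t=J_t$, and let $\mathcal G$ consist of the other regular values. Both are open, because $J_t$ moves continuously while $t$ stays regular.

\begin{claim}
We have $|\mathcal C|\le\sqrt A$.
\end{claim}
\begin{subproof}
Suppose that $t\in\mathcal C$. The curve $J_t$ has length at most $\theta(t)$, and surrounds $z_0$ but not $0$. So it meets the ray $\{z_0e^x\colon x\in\R\}$ on both sides of $z_0$, and therefore $t=\tau(z_0e^x)$ for some $x\in(0,\theta(t)/2]$. The function $x\mapsto\tau(z_0e^x)$ is $1$-Lipschitz on each interval on which it is defined. Hence $|\{t\in\mathcal C\colon\theta(t)\le s\}|\le s/2$ for $s>0$, and
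\[
A\ge\int_{\mathcal C}\theta\,dt\ge\int_0^{2|\mathcal C|}\big(|\mathcal C|-s/2\big)\,ds=|\mathcal C|^2.\qedhere
\]
\end{subproof}

\begin{claim}
For almost every $t\in\mathcal G$,
\begin{equation}\label{eq:three}
\theta E'\ge1,\qquad\theta E'\ge2\pi E,\qquad\theta E'\ge E^2/m^2.
\end{equation}
\end{claim}
\begin{subproof}
The set $I_t$ is a union of arcs of total length at most $\theta(t)$, and $h$ vanishes at their ends. By the maximum principle, $h\ge1/2$ somewhere on $I_t$. So $\int_{I_t}|\nabla h|\,ds\ge1$, and the first inequality follows from \eqref{eq:Eprime} and the Cauchy-Schwarz inequality.

With norms in $L^2(I_t)$, Wirtinger's inequality gives $\|h\|\le(\theta/\pi)\|\partial h/\partial s\|$. So, by \eqref{eq:energy},
\[
E\le\frac\theta\pi\Big\|\frac{\partial h}{\partial s}\Big\|\,\Big\|\frac{\partial h}{\partial n}\Big\|\le\frac{\theta}{2\pi}\|\nabla h\|^2\le\frac{\theta E'}{2\pi}.
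\]
Finally, \eqref{eq:energy} also gives $E\le m\sqrt\theta\,\|\nabla h\|$, which implies the third inequality.
\end{subproof}

Suppose that $|\mathcal G|>2\sqrt A$. Choose $t_1<t_2$ so that $\mathcal G\cap(0,t_1)$ and $\mathcal G\cap(t_2,d)$ both have measure $\sqrt A$. We use \eqref{eq:CS} and \eqref{eq:three} three times. Integrating $E'$ over the first of these sets gives $E(t_1)\ge1$. Integrating $E'/E^2$ over the second gives $E(t_2)\le m^2$. Integrating $E'/E$ over the rest of $\mathcal G$ then gives
\[
2\log m\ge\log\frac{E(t_2)}{E(t_1)}\ge\frac{2\pi}A\big(|\mathcal G|-2\sqrt A\big)^2.
\]
So, in every case, $|\mathcal G|\le\sqrt{A\log m/\pi}+2\sqrt A$. Since $d-2\epsilon=|\mathcal G|+|\mathcal C|$ and $\epsilon$ is arbitrary, the lemma follows.
\end{proof}

We now construct the path. Choose $z_0$ so that $u(z_0)>2\log_+M(1,f)$, and so that $u(z_0)$ exceeds a large absolute constant. Given $z_j$, set
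\[
y_j:=\log u(z_j),\qquad\Lambda_j:=y_j^{1/9},\qquad B_j(t):=B(z_j,t;u(z_j)/2).
\]
Let $d_j$ be the largest $t\in(0,\Lambda_j]$ such that $u\le e^{\Lambda_j}u(z_j)$ on $B_j(t)$. Set $B_j:=B_j(d_j)$, and let $z_{j+1}$ be a point of $\overline{B_j}$ at which $u$ is largest. By the maximum principle,
\begin{equation}\label{eq:greedy}
u(z)<u(z_{j+1}),\qfor z\in B_j.
\end{equation}
Thus $\Delta_j:=y_{j+1}-y_j$ lies in $(0,\Lambda_j]$. Moreover,
\begin{equation}\label{eq:either}
d_j=\Lambda_j\quad\text{or}\quad\Delta_j=\Lambda_j.
\end{equation}
Indeed, if $d_j<\Lambda_j$, then each ball $B_j(t)$ with $t>d_j$ contains a point where $u>e^{\Lambda_j}u(z_j)$. A limit of such points, as $t\to d_j$, has inner distance at most $d_j$ from $z_j$, and so lies in $\overline{B_j}$.

By the Arzel\`a-Ascoli theorem, there is a curve $\gamma_j$ from $z_j$ to $z_{j+1}$, of length at most $d_j$, such that
\begin{equation}\label{eq:onpath}
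u(z)\ge u(z_j)/2,\qfor z\in\gamma_j.
\end{equation}
Let $\Gamma$ be the concatenation of $\gamma_0,\gamma_1,\ldots$, and note that $\Gamma\subset\{|z|>1\}$. We call the index $j$ \emph{ordinary} if $B_j$ is not encircling. The next two propositions deal with ordinary steps, and with steps that are not too short.

\begin{proposition}\label{prop:ordinary}
The number of ordinary $j$ with $y_j\le Y$ is $O(Y^{8/9})$. Moreover, for each ordinary $j$ there are open sets $V_j,W_j\subset B_j$ such that the sets $V_j$ are pairwise disjoint, the sets $W_j$ are pairwise disjoint, and
\begin{equation}\label{eq:step}
d_j\le\sqrt{\area V_j}\,\big(\sqrt{\Delta_j/\pi}+3\big)+4\sqrt{\area W_j}.
\end{equation}
\end{proposition}
\begin{proof}
Let $j$ be ordinary. If $d_j=\Lambda_j$, then Lemma~\ref{lem:area}, with $m=2e^{\Delta_j}$ and $\area B_j\le4\pi\Lambda_j$, gives
\[
\sqrt{\Delta_j+\log2}\ge\tfrac12\sqrt{\Lambda_j}-3\sqrt\pi.
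\]
Since $\Lambda_j\ge\Lambda_0$ is large, in both cases of \eqref{eq:either} we have $\Delta_j\ge\Lambda_j/5\ge\log4$. In particular, there are $O(2^{8k/9})$ ordinary $j$ with $2^k\le y_j<2^{k+1}$, and the first statement follows.

Let $s$ be the largest radius such that $u\le2u(z_j)$ on $W_j:=B_j(s)$. Since $u(z_{j+1})\ge4u(z_j)$, we have $s<d_j$. As in the proof of \eqref{eq:either}, there is a point $z'$, at inner distance at most $s$ from $z_j$, with $u(z')=2u(z_j)$. Set
\[
V_j:=B(z',d_j-s;u(z_j))\subset B_j.
\]
Apply Lemma~\ref{lem:area} to $W_j$ with $m=3$, and to $V_j$ with $m=e^{\Delta_j}$. Adding the results gives \eqref{eq:step}.

By \eqref{eq:greedy}, we have $u(z_j)<u<u(z_{j+1})$ on $V_j$. On $W_j$ we have $u(z_j)/2<u\le u(z_{j+1})/2$. This proves the disjointness.
\end{proof}

We use this in the following form. Suppose that $\mathcal J$ is a set of ordinary indices with $y_j\le Y$, and that $w_j>0$ are weights for which both $\sum_{\mathcal J}w_j^2\area V_j$ and $\sum_{\mathcal J}w_j^2\area W_j$ are at most $\pi S$. Then, by the Cauchy-Schwarz inequality,
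\begin{equation}\label{eq:sum}
\sum_{j\in\mathcal J}w_jd_j\le\sqrt S\,\bigg(\Big(\sum_{j\in\mathcal J}\Delta_j\Big)^{1/2}+O(Y^{4/9})\bigg).
\end{equation}

\begin{proposition}\label{prop:long}
Suppose that $0<\epsilon\le1$, $Y\ge y_0$ and $R>0$. The number of $j$ such that $d_j\ge\epsilon$, $y_j\le Y$ and $\gamma_j$ meets $\{R/e\le|z|\le R\}$ is $O(Y^{2/9}\epsilon^{-2})$, with an absolute constant.
\end{proposition}
\begin{proof}
For these $j$, the balls $B_j(\epsilon/2)$ are pairwise disjoint. For if $j<k$ and $B_j(\epsilon/2)$ meets $B_k(\epsilon/2)$, then $z_k\in B_j(\epsilon)\subset B_j$, contrary to \eqref{eq:greedy}. These balls are not encircling. So, by Lemma~\ref{lem:area} with $m=2e^{\Lambda_j}$, each has area at least a constant multiple of $\epsilon^2Y^{-1/9}$. They all lie in an annulus of area $O(Y^{1/9})$, and the result follows.
\end{proof}

If $\gamma_j$ meets $D(0,r)$, then \eqref{eq:onpath} gives
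\begin{equation}\label{eq:ybound}
y_j\le\log\log M(r,f)+1.
\end{equation}
Every $j$ is ordinary or has $d_j\ge1$. So the two propositions show that only finitely many $\gamma_j$ meet $D(0,r)$, and thus $\Gamma$ is a path to infinity.

If $j$ is not ordinary, then $B_j$ contains a Jordan curve that surrounds $D(0,|z_j|e^{-\Lambda_j})$. By \eqref{eq:greedy} and the maximum principle,
\begin{equation}\label{eq:encircle}
\log M(|z_j|e^{-\Lambda_j},f)\le u(z_{j+1}).
\end{equation}
If the increasing sequence $(y_j)$ were bounded, then only finitely many $j$ would be ordinary, and \eqref{eq:encircle} would contradict the fact that $z_j\to\infty$. Hence $y_j\to\infty$, and $\Gamma$ is an asymptotic path by \eqref{eq:onpath}. It remains to verify the three properties, and we begin with (b).

\begin{proof}[Proof of (b)]
For $y\ge y_0$, define $\xi(y)$ by $\log\log M(e^{\xi(y)},f)=y$. Given a large index $q$, let $p\le q$ be minimal such that all $j$ with $p\le j<q$ are ordinary. Either $p=0$, or \eqref{eq:encircle} holds with $j=p-1$. In both cases
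\[
\log|z_p|\le\xi(y_p)+2\Lambda_q+O(1).
\]
Set $X:=2\Lambda_q+\sum_{p\le j<q}d_j$. The balls $B_j$ with $p\le j<q$ lie in an annulus of area $2\pi X$. So \eqref{eq:sum}, with $w_j=1$ and $S=2X$, gives
\[
X\le2\Lambda_q+\sqrt{2X}\big(\sqrt{y_q-y_p}+O(y_q^{4/9})\big).
\]
Dividing by $\sqrt X\ge\sqrt{2\Lambda_q}$ and squaring, we obtain $X\le2(y_q-y_p)+o(y_q)$ as $q\to\infty$. Hence
\begin{equation}\label{eq:position}
\log|z|\le\log|z_p|+X\le\xi(y_p)+2(y_q-y_p)+o(y_q),\qfor z\in\gamma_q.
\end{equation}

Since $f$ is transcendental, $\xi(y_p)\le\xi(y_q)=o(e^{y_q})$. So \eqref{eq:onpath} and \eqref{eq:position} show that $\log|z|=o(u(z))$ along $\Gamma$. If $0<\mu<\lambda_*(f)$, then $\xi(y)\le y/\mu+O(1)$ and $2<1/\mu$. So \eqref{eq:position} gives $\log|z|\le(1/\mu+o(1))y_q$ on $\gamma_q$. With \eqref{eq:onpath}, this proves the second statement, which is trivial when $\lambda_*(f)=0$.
\end{proof}

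\begin{proof}[Proof of (a) and (c)]
Let $r$ be large, and set $Y:=\log\log M(r,f)+1$ and $\epsilon:=Y^{-1/18}$. By \eqref{eq:ybound}, we need only consider indices with $y_j\le Y$.

First consider those with $d_j\ge\epsilon$. The part of $\gamma_j$ in $\{|z|\le R\}$ has Euclidean length at most $RY^{1/9}$. Apply Proposition~\ref{prop:long} with $R=re^{-k}$, for $k\ge0$. We find that these curves contribute to $\ell(r,\Gamma)$ at most
\begin{equation}\label{eq:longtotal}
\sum_{k\ge0}re^{-k}\,Y^{1/9}\cdot O(Y^{2/9}\epsilon^{-2})=O(rY^{4/9}).
\end{equation}

Next, let $\mathcal J$ be any non-empty set of indices such that $d_j<\epsilon$ and $\gamma_j$ meets $D(0,r)$. These indices are ordinary. For $j\in\mathcal J$, we have $B_j\subset D(0,e^{2\epsilon}r)$, and $|z|\ge e^{-\epsilon}|z_j|$ on $B_j$. So $|z_j|^2\area V_j$ is at most $e^{2\epsilon}$ times the Euclidean area of $V_j$, and similarly for $W_j$. By disjointness, we can apply \eqref{eq:sum} with $w_j=|z_j|$ and $S=e^{6\epsilon}r^2$.

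The Euclidean length of $\gamma_j$ is at most $e^\epsilon|z_j|d_j$. The intervals $(y_j,y_{j+1})$ are disjoint, and $y_{j+1}\le Y+Y^{1/9}$. So the curves $\gamma_j$ with $j\in\mathcal J$ have total Euclidean length at most
\begin{equation}\label{eq:shorttotal}
e^{4\epsilon}r\Big(\big(Y+Y^{1/9}-\min_{j\in\mathcal J}y_j\big)^{1/2}+O(Y^{4/9})\Big).
\end{equation}
Taking $\mathcal J$ as large as possible, and adding \eqref{eq:longtotal}, we obtain
\[
\ell(r,\Gamma)\le r\big(Y^{1/2}+O(Y^{4/9})\big).
\]
This proves (a).

Now suppose that $\rho(f)<\infty$, so that $Y\le(\rho(f)+o(1))\log r$. By (a), we have $\ell(r/\log r,\Gamma)=o(r)$. So we need to include in $\mathcal J$ only those $j$ for which $\gamma_j$ meets $\{r/\log r\le|z|<r\}$. By (b), these satisfy $y_j\ge(\lambda_*(f)-o(1))\log r$. Thus (c) follows from \eqref{eq:longtotal} and \eqref{eq:shorttotal}.
\end{proof}

\section{Functions of prescribed order}\label{S.order}
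We first treat the class $\B$, where a single winding tract is enough.

\begin{proof}[Proof of Theorem~\ref{theo:B}]
Set $\mu:=\rho-1/2$ and $r_0:=0$. For $n\ge1$, set $N_n:=n!$ and $r_n:=\exp(\pi^2N_n^2/\mu)$. Let $\vartheta$ be continuous, with $\vartheta(0)=0$ and with slope $2\pi N_n/r_n$ on $[r_{n-1},r_n]$. Let $\sigma$ be as in Lemma~\ref{lem:cost}, and let $f\in\B$ be given by Proposition~\ref{prop:slit}.

For $r_{n-1}\le r\le r_n$ we have, as $n\to\infty$,
\[
\frac12\int_0^rs\,\vartheta'(s)^2\,ds\le\pi^2\sum_{k<n}N_k^2+\pi^2N_n^2\frac{r^2}{r_n^2}
=\mu\Big((1+o(1))\log r_{n-1}+\frac{r^2}{r_n^2}\log r_n\Big).
\]
The right-hand side is at most $(\mu+o(1))\log r$. Indeed, if $r\le r_n/\log r_n$, then the last term tends to zero; otherwise $\log r\sim\log r_n$ and $\log r_{n-1}=o(\log r)$. So Lemma~\ref{lem:cost} gives $\log P^*(r)\le(\rho+o(1))\log r$, and hence $\rho(f)\le\rho$.

Let $\Gamma$ be an asymptotic path of $f$. Since $f\to0$ on $\sigma$, the set $\Gamma\cap\sigma$ is bounded. For large $n$ we have $r_{n-1}<r_n/N_n$, and so $\sigma$ contains a rotated copy of $r_n\Sigma_{N_n}$. By Lemma~\ref{lem:spiral},
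\[
\ell(r_n,\Gamma)\ge(1-o(1))\,\pi N_nr_n=(1-o(1))\,r_n\sqrt{\mu\log r_n}.
\]
This is the required estimate. Since $\lambda_*(f)=1/2$, Theorem~\ref{theo:main}(c) now shows that $\rho(f)\ge\rho$.
\end{proof}

The loss of $1/2$ here is caused by the slit being unbounded. To avoid it, we treat each spiral separately, using a Cauchy integral over a closed curve. This produces a Faber polynomial.

\begin{lemma}\label{lem:poly}
For all sufficiently large $N$, there is a polynomial $p_N$ with $p_N(0)=1$ such that the following hold.
\begin{enumerate}[(i)]
\item $|p_N|\le1/e$ on $\Sigma_N$.
\item In the disc $\{|z|\le1/(4N)\}$ there is a branch of $\log p_N$, with $|\log p_N(z)|\le1600N^3|z|$.
\item $\log|p_N(z)|\le N^3e^{\pi^2N^2}\log(8+8|z|)$, for $z\in\C$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Phi$ map $\C\setminus\Sigma_N$ conformally onto $\{|w|>1\}$, fixing infinity. Then $g:=\log|\Phi|$ is the Green's function with pole at infinity. The arc $\Sigma_N$ lies in the closed unit disc. Its capacity is at least a quarter of its diameter, and so at least $1/8$. Hence
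\begin{equation}\label{eq:green}
\log|z|\le g(z)\le\log(8+8|z|).
\end{equation}
By Harnack's inequality, $g(0)/3\le g\le3g(0)$ on the disc $D:=\{|z|\le1/(2N)\}$.

Take $\vartheta(s):=2\pi N\min\{s,1\}$ in Lemma~\ref{lem:cost}, so that $\Sigma_N\subset\sigma$. By \eqref{eq:green} and the maximum principle, $g\ge(\log2)P/P^*(2)$ on $D(0,2)\setminus\sigma$. So there is an absolute constant $c_0>0$ such that
\[
3g(0)\ge\log2\cdot\frac{P^*(1/(2N))}{P^*(2)}\ge c_0N^{-1/2}e^{-\pi^2N^2}.
\]
Set $\nu:=\lceil60N^2/g(0)\rceil$. For large $N$,
\begin{equation}\label{eq:nu}
20N^2\le\nu\le N^3e^{\pi^2N^2}\le e^{10N^2}.
\end{equation}

Let $F$ be the polynomial part of $\Phi^\nu$ at infinity, which has degree $\nu$. With $\psi:=\Phi^{-1}$, consider
\[
I(z):=\frac1{2\pi i}\int_{|w|=1+1/\nu}\frac{w^\nu\psi'(w)}{\psi(w)-z}\,dw.
\]
By Cauchy's formula, $I(z)=F(z)$ if $z\in\Sigma_N$, and $I(z)=F(z)-\Phi(z)^\nu$ if $|\Phi(z)|\ge1+2/\nu$. In both cases $\psi$ omits $z$ in $D(w,1/\nu)$, for each $w$ on the contour. So $|\psi'(w)|\le4\nu|\psi(w)-z|$ by Koebe's quarter theorem, and
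\[
|I(z)|\le4\nu(1+1/\nu)^{\nu+1}\le16\nu.
\]

On $D$ we have $|\Phi|^\nu\ge e^{20N^2}\ge\nu^2$, and in particular $|\Phi|\ge1+2/\nu$. Therefore $1/2\le|F/\Phi^\nu|\le2$ on $D$. Set $p_N:=F/F(0)$. Then $|p_N|\le32/\nu$ on $\Sigma_N$, which gives (i). On $D$ the polynomial $p_N$ has no zeros, and $\log|p_N|\le\log4+3\nu g(0)\le200N^2$. So (ii) follows from the Borel-Carath\'eodory inequality. Finally, (i) and the maximum principle give $\log|p_N|\le\nu g$ outside $\Sigma_N$. Thus (iii) follows from \eqref{eq:green} and \eqref{eq:nu}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:sharp}]
Fix positive real numbers $\rho_n$ that tend to $\rho$. Set $r_0:=1$ and $Q_0:=1$. For integers $N_n$ to be chosen, define
\[
r_n:=e^{\pi^2N_n^2/\rho_n},\quad s_n:=\frac{r_n}{N_n^7},\quad q_n(z):=p_{N_n}(z/r_n)^{N_n^3},\quad Q_n:=Q_{n-1}q_n.
\]
We choose $N_n$ inductively, so large that $N_n\ge1600\cdot2^n$, that $s_n>2r_{n-1}$, and that
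\begin{align}
\log M(r_n,Q_{n-1})&\le N_n^3,\label{eq:Q1}\\
\log M(r,Q_n)&\le r^{(1+1/n)\rho_n},\qfor r\ge s_n.\label{eq:Q2}
\end{align}
To see that this is possible, fix $n$ and the polynomial $Q_{n-1}$, and let $N_n\to\infty$. The left-hand side of \eqref{eq:Q1} is $O(N_n^2)$. By Lemma~\ref{lem:poly}(iii), the left-hand side of \eqref{eq:Q2} is $O(N_n^6r_n^{\rho_n}\log r)$, and $N_n^6r_n^{\rho_n}=s_n^{\rho_n+o(1)}$.

By Lemma~\ref{lem:poly}(ii), we have $|\log q_n(z)|\le2^{-n}$ for $|z|\le s_n$. Hence $f:=\prod_{n\ge1}q_n$ is entire, with $f(0)=1$. Each $q_n$ has a zero, of modulus greater than $s_n$, and so $f$ is transcendental. By \eqref{eq:Q2},
\[
\log M(r,f)\le r^{(1+1/n)\rho_n}+1,\qfor s_n\le r\le s_{n+1}.
\]
Thus $\rho(f)\le\rho$, and $\log\log M(r_n,f)\le(1+o(1))\pi^2N_n^2$.

By \eqref{eq:Q1} and Lemma~\ref{lem:poly}(i), we have $|Q_n|\le1$, and hence $|f|\le e$, on $r_n\Sigma_{N_n}$. So an asymptotic path $\Gamma$ meets only finitely many of these arcs. By Lemma~\ref{lem:spiral},
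\[
\ell(r_n,\Gamma)\ge(1-o(1))\,\pi N_nr_n=(1-o(1))\,r_n\sqrt{\rho_n\log r_n}.
\]
Both inequalities of the theorem follow. The second, together with Theorem~\ref{theo:main}(c), shows that $\rho(f)\ge\rho$.
\end{proof}

\section{Finite asymptotic values}\label{S.finite}
A path on which $f$ is bounded has to follow the slit rather than the tract. We exploit this with a slit that oscillates at all scales.

\begin{proof}[Proof of Theorem~\ref{theo:finite}]
Let $k\colon[0,1]\to\C$ be the standard parametrisation of the von Koch curve from $0$ to $1$. Extend it to $[0,\infty)$ by the relation $k(4t)=3k(t)$, and set $\sigma:=k([0,\infty))$. It is well known, see \cite{Tuk}, that for $d:=\log4/\log3$ and some $C_0>1$,
\begin{equation}\label{eq:koch}
C_0^{-1}|s-t|\le|k(s)-k(t)|^d\le C_0|s-t|.
\end{equation}
By scaling, this holds for all $s,t\ge0$. Let $T$, $Z$ and $P$ be as in Section~\ref{S.background}, and let $f\in\B$ be given by Proposition~\ref{prop:slit}. Then $f\to0$ along $\sigma$, and hence along any polygonal path that follows $\sigma$ closely enough.

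The automorphism $z\mapsto3z$ of $T$ corresponds under $Z$ to an automorphism of $\HH$ that fixes $0$ and $\infty$, and whose iterates tend to $\infty$. So $Z(3z)=3^\alpha Z(z)$ for some $\alpha>0$. It follows that $Z(z)=O(|z|^\alpha)$, and that $f$ has finite order.

\begin{claim}
There are $C,\beta>0$ such that $\dist(z,\sigma)\le C|z|\big(P(z)/|z|^\alpha\big)^\beta$, for $z\in T$.
\end{claim}
\begin{subproof}
We use standard facts about quasiconformal maps, which can be found in \cite{Ahl}. The curve $\sigma$ lies in the sector $0\le\arg z\le\pi/6$. Together with \eqref{eq:koch}, this shows that $(-\infty,0]\cup\sigma$ satisfies Ahlfors' three-point condition. So there is a quasiconformal map $h\colon\C\to\C$ with $h((-\infty,0])=\sigma$.

The map $\omega:=\sqrt{h^{-1}\circ Z^{-1}}$ is a quasiconformal self-map of $\HH$ that fixes infinity, and it extends to the plane by reflection. Quasiconformal maps of the plane are locally H\"older continuous. Hence $Z^{-1}=h(\omega^2)$ is H\"older continuous, with some exponent $\beta$, on bounded subsets of $\overline\HH$. Since $Z^{-1}(i\Ima Z(z))\in\sigma$, the claim follows for $1\le|z|\le3$. The general case follows by scaling.
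\end{subproof}

Fix $0<\eta<\min\{\alpha\beta,1\}$, and suppose that $f$ is bounded on a path to infinity $\Gamma$. By Proposition~\ref{prop:slit}, we have $P(z)=O(\log|z|)$ along $\Gamma$. So, by the claim, $\dist(z,\sigma)\le|z|^{1-\eta}$ for all large $z\in\Gamma$.

Let $r$ be large, and set $\delta:=r^{1-\eta}$. Take a subcurve of $\Gamma$ that crosses the annulus $\{r/2<|z|<r\}$, and divide it into at most $\ell(r,\Gamma)/\delta+1$ pieces of length at most $\delta$. For each division point, including the two ends, choose a point $k(t_i)$ within distance $\delta$. Consecutive points $k(t_i)$ are at most $3\delta$ apart, while the first and last are at least $r/3$ apart. By \eqref{eq:koch},
\[
(r/3)^d\le C_0\sum_i|t_{i+1}-t_i|\le C_0^2\Big(\frac{\ell(r,\Gamma)}\delta+1\Big)(3\delta)^d.
\]
So $\ell(r,\Gamma)$ is at least a constant multiple of $r^{1+\eta(d-1)}$, for all large $r$. The theorem follows with $c:=\eta(d-1)/2$.
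\end{proof}

\end{document}
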